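\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sz}{size}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator*{\avg}{avg}

\title[Property (T) in ultraproducts of Haagerup factors]{On property (T) subalgebras of ultraproducts of Haagerup factors}
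\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a property (T) subalgebra of an ultraproduct of II$_1$ factors with the Haagerup property is always contained in an ultraproduct of matrix subalgebras. This confirms a conjecture of Peterson, with no hypothesis on the relative commutant, and it remains true for factors that only have the Haagerup property relative to an amenable subalgebra. We deduce that no such factor has the $\forall\exists$-theory of a property (T) factor or of a matrix ultraproduct, that the hyperfinite II$_1$ factor is determined among the separable ones by its first-order theory, and that some separable II$_1$ factor embeds into no ultraproduct of Haagerup algebras.
\end{abstract}
\maketitle

\section{Introduction}

Much of the structure theory of II$_1$ factors rests on the tension between two properties of completely positive maps near the identity. A tracial von Neumann algebra has the \textbf{Haagerup property} if its identity map is a pointwise limit of subunital, subtracial completely positive maps that are compact on $L^2$. The hyperfinite II$_1$ factor $\cR$ and the free group factors $L(\F_n)$ are examples. It has \textbf{property (T)} if subunital, subtracial completely positive maps that tend to the identity pointwise must do so uniformly on the unit ball, as happens for $L(\SL_3(\Z))$. The basic fact relating the two goes back to Connes and Jones \cite{CJ}.

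\begin{thm}\label{thm:CJ}
A II$_1$ factor with property (T) does not embed into a II$_1$ factor with the Haagerup property.
\end{thm}

This obstruction disappears in ultrapowers. Indeed, $L(\SL_3(\Z))$ embeds into an ultraproduct of matrix algebras, and hence into an ultrapower of any II$_1$ factor. It is therefore not clear that the Haagerup property leaves any trace on the first-order theory of a factor.

The test case has been the free group factors. Goldbring and Pi \cite{GP} asked whether they are elementarily equivalent to one another, a question now subsumed by the isomorphism theorem announced in \cite{OpenAI}. They also asked how the theory and the $\forall\exists$-theory of $L(\F_n)$ compare with those of matrix ultraproducts \cite[Questions 5.1 and 5.4]{GP}. Peterson showed that both differ, and that $L(\F_n)$ is not elementarily equivalent to a property (T) factor. His tool is the following result \cite[Theorem 1.3]{Pet}.

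\begin{thm}\label{thm:Pet}
If $P\subseteq L(\F_n)^\cU$ is a property (T) subfactor whose relative commutant is a factor, then $P\subseteq\prod_\cU A_i$ for some matrix subfactors $A_i\subseteq L(\F_n)$.
\end{thm}

Peterson's proof moves $P$ along a continuous path of automorphisms, and it applies to tensor products of factors with a weakly coarse malleable deformation. The Haagerup property provides no such path. Nevertheless, he conjectured in \cite{Pet} that Theorem \ref{thm:Pet} holds for all Haagerup factors. His conjecture is recorded in \cite[Problem 12]{KE} in the following stronger form.

\begin{conj}\label{conj}
If $N$ is a II$_1$ factor with the Haagerup property and $P\subseteq N^\cU$ has property (T), then $P\subseteq\prod_\cU A_i$ for some finite-dimensional subalgebras $A_i\subseteq N$.
\end{conj}

We prove this conjecture for a larger class of factors. Let $\cH$ be the class of II$_1$ factors that have the Haagerup property relative to some amenable subalgebra (Definition \ref{def:H}). Besides the Haagerup factors, it contains every factor $L^\infty(X)\rtimes\Lambda$ coming from a probability measure preserving action of a Haagerup group, for example $L(\Z^2\rtimes\SL_2(\Z))$.

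\begin{main}\label{main:1}
Suppose that $N_i\in\cH$ for all $i$ and that $P\subseteq\prod_\cU N_i$ is a von Neumann subalgebra with property (T). Then there are matrix subfactors $A_i\subseteq N_i$ such that $P\subseteq\prod_\cU A_i$.
\end{main}

Thus matrices are the only reason that Theorem \ref{thm:CJ} fails in ultraproducts. Neither $P$ nor its relative commutant is assumed to be a factor, so Theorem \ref{main:1} strengthens Theorem \ref{thm:Pet} even for $L(\F_n)$. We give three applications. The first extends Peterson's separation results from the free group factors to all of $\cH$, uniformly.

\begin{main}\label{main:2}
Let $M$ be a II$_1$ factor with an irreducible property (T) subfactor, for instance a property (T) factor or a matrix ultraproduct. Then there is a $\forall\exists$-sentence $\sigma$ such that $\sigma^M>0$ and $\sigma^N=0$ for every $N\in\cH$.
\end{main}

\begin{main}\label{main:3}
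A separable factor $N\in\cH$ is isomorphic to $\cR$ in each of the following cases:
\begin{enumerate}
\item $N$ embeds existentially into a II$_1$ factor with property (T);
\item $N$ is elementarily equivalent to $\cR$.
\end{enumerate}
\end{main}

Part (1) answers \cite[Problem 11]{KE}. That free group factors admit no such embedding was shown in \cite[Theorem C]{KE23}, and this was extended in \cite{Pet}. Our last application says that the Connes embedding problem still has a negative answer when $\cR$ is replaced by arbitrary Haagerup algebras.

\begin{main}\label{main:4}
There is a separable II$_1$ factor that embeds into no ultraproduct of tracial von Neumann algebras with the Haagerup property.
\end{main}

Here is the idea behind Theorem \ref{main:1}. If the conclusion fails, then averaging a compact map over lifts of the generators of $P$ makes it ``more compact'' by a definite factor, while property (T) says that the map still almost fixes these generators. Repeating this should give a contradiction. However, the number of repetitions needed is unbounded in $i$, and each one loses a small corner of $N_i$. We therefore do not iterate. We fill part of $N_i$ greedily with corners carrying maps that are as compact as possible, and we apply property (T) once, to all these corners together. One of the corners is then improved, contrary to its choice.

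The greedy exhaustion is modeled on Kun's decomposition of sofic approximations of Kazhdan groups into expanders \cite{Kun}. Using a resolvent to carry out such an exhaustion for noncommuting projections is an idea that we recall from recent work of Alekseev, Liu, and Thom on commutants of Kazhdan groups in matrix ultraproducts. We cite that work from memory and use no result from it. The final passage from almost invariant operators to matrix subfactors follows Connes \cite{Connes} and Haagerup \cite{Haa}, and a version of it appears in \cite{Pet}.

Section 2 fixes notation and collects some estimates. The exhaustion takes place in a single algebra and occupies Section 3. We prove Theorem \ref{main:1} in Section 4 and the other three theorems in Section 5.

\section{Preliminaries}

\subsection{Ultraproducts and first-order theories}

We refer to \cite{AP} for II$_1$ factors and their bimodules, and to \cite{FHS} for their model theory. Subalgebras are unital. All ultrafilters are countably incomplete, as every nonprincipal ultrafilter on $\mathbb N$ is, and ``for most $i$'' means for a set of $i$ in the ultrafilter.

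By the Keisler--Shelah theorem, $M$ and $N$ are \textbf{elementarily equivalent} exactly when $M^\cU\cong N^\cU$ for some $\cU$. An inclusion $N\subseteq M$ is \textbf{existential} exactly when the diagonal embedding of $N$ into some $N^\cU$ extends to $M$. A \textbf{$\forall\exists$-sentence} has the form $\sup_{\vec x}\inf_{\vec y}\varphi(\vec x,\vec y)$ with $\varphi$ quantifier-free.

\subsection{Subtracial vectors}

Let $(M,\tau)$ be a tracial von Neumann algebra. We call a normal completely positive map $\Phi:M\to M$ \textbf{subtracial} if $\Phi(1)\leq1$ and $\tau\circ\Phi\leq\tau$. Such a map extends to a contraction on $L^2(M)$, and its adjoint $\Phi^*$ is again subtracial.

\begin{defn}
A vector $\xi$ in a Hilbert $M$-bimodule is \textbf{subtracial} if $\|a\xi\|\leq\|a\|_2$ and $\|\xi a\|\leq\|a\|_2$ for all $a\in M$. Its \textbf{coefficient} is the subtracial map $\Phi_\xi$ determined by
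\[
\ip{\Phi_\xi(a)}{b}=\ip{a\xi}{\xi b}.
\]
We say that $\xi$ is \textbf{symmetric} if $\Phi_\xi=\Phi_\xi^*$.
\end{defn}

Every subtracial map is a coefficient. We put $h_\xi:=\Phi_\xi^*(1)$, so that $\|a\xi\|^2=\tau(a^*ah_\xi)$. Coefficients add under direct sums, and a direct sum of symmetric vectors $\xi_j$ is subtracial as soon as $\sum_jh_{\xi_j}\leq1$.

For a finitely supported probability measure $\nu$ on the unit ball of $M$, define a contraction on every bimodule by
\[
T_\nu\xi:=\int w\xi w^*\,d\nu(w).
\]
It preserves subtraciality. Writing $U_{w,v}(a):=v^*aw$, we have
\begin{equation}\label{eq:coef}
\Phi_{T_\nu\xi}=\iint U_{w,v}^*\,\Phi_\xi\,U_{w,v}\,d\nu(w)\,d\nu(v)
\end{equation}
as operators on $L^2(M)$, because $\ip{aw\xi w^*}{v\xi v^*b}=\ip{v^*aw\xi}{\xi v^*bw}$. In particular $T_\nu$ preserves symmetry, and $h_{w\xi w^*}=w\Phi_\xi(w^*w)w^*$ for symmetric $\xi$.

We identify the \textbf{coarse bimodule} with the Hilbert--Schmidt operators on $L^2(M)$, where $M$ acts on either side by composition with left multiplications. Let $\lambda(\nu)\leq 1$ be the norm of $T_\nu$ on this bimodule. A bimodule is \textbf{weakly coarse} if it is weakly contained in the coarse one, in which case $T_\nu$ has norm at most $\lambda(\nu)$ on it. Weakly coarse bimodules are closed under direct sums and under fusion, on either side, with arbitrary bimodules.

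Given a list $F=(y_1,y_1^*,\ldots,y_n,y_n^*)$ of contractions in $M$, we define a seminorm on every bimodule, and in particular on $M\subseteq L^2(M)$, by
\[
D(\xi):=\Big(\avg_{y\in F}\|y\xi-\xi y\|^2\Big)^{1/2}.
\]
All lists below have this self-adjoint form.

\begin{lem}\label{lem:D}
Let $\xi$ be subtracial, let $w\in M$ be a contraction, and let $a\in M$ be positive.
\begin{enumerate}
\item $D(w\xi w^*)\leq D(\xi)+2D(w)$ and $D(h_\xi)\leq2D(\xi)$.
\item $D(f(a))\leq\operatorname{Lip}(f)D(a)$ for every Lipschitz function $f$.
\item Every interval $I\subseteq[s,\infty)$ of length $s>0$ contains a point $t$ with
\[
D(1_{[t,\infty)}(a))^2\leq2s^{-2}\|a\|_2D(a).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (1) is the Leibniz rule. The second follows from the identity $\tau(b[y,h_\xi])=\ip{[y,\xi]}{b^*\xi}-\ip{b\xi}{[y^*,\xi]}$ for $b\in M$.

Let $\mu$ be the measure on $\mathbb R^2$ with $\mu(X\times Y)=\avg_y\|1_X(a)y1_Y(a)\|_2^2$. Then $D(f(a))^2=\int|f(r)-f(r')|^2d\mu$ for bounded Borel $f$, which gives (2). By Cauchy--Schwarz, it also gives
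\[
\int_ID(1_{[t,\infty)}(a))^2dt\leq\int_{\max(r,r')\geq s}|r-r'|\,d\mu\leq D(a)\big(2s^{-2}\|a\|_2^2\big)^{1/2},
\]
and (3) follows.
\end{proof}

\subsection{Property (T) and the Haagerup property}

We use the following definitions; see \cite{Popa}.

\begin{defn}\label{def:H}
Let $B\subseteq N$ and $P$ be tracial von Neumann algebras.
\begin{enumerate}
\item $N$ has the \textbf{Haagerup property relative to $B$} if there is a net of $B$-bimodular subtracial maps on $N$ that converges to the identity pointwise in $\|\cdot\|_2$ and that lies, as a net of operators on $L^2(N)$, in the norm-closed ideal of the basic construction $\langle N,e_B\rangle$ generated by $e_B$.
\item $P$ has \textbf{property (T)} if for every $\varepsilon>0$ there are a finite set $F\subseteq U(P)$ and $\delta>0$ such that every subtracial map $\Phi$ with $\max_{u\in F}\|\Phi(u)-u\|_2\leq\delta$ satisfies $\|\Phi(a)-a\|_2\leq\varepsilon$ whenever $\|a\|\leq1$.
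\end{enumerate}
\end{defn}

For $B=\C$, (1) is the usual Haagerup property. Property (T) factors in the sense of \cite{CJ} satisfy (2), and so does every tracial von Neumann algebra generated by a representation of a Kazhdan group. Applying (2) to conditional expectations shows that a property (T) algebra is separable.

\begin{lem}\label{lem:T}
Suppose that $P$ has property (T) and $\varepsilon>0$. There are a list $F$ of unitaries of $P$, containing any prescribed finite set of unitaries, and $\delta>0$ such that:
\begin{enumerate}
\item Every subtracial vector $\xi$ over $P$ with $D(\xi)\leq\delta$ satisfies $\|[u,\xi]\|\leq\varepsilon/2$ for all $u\in U(P)$.
\item Let $P\subseteq\prod_\cU N_i$, lift $F$ to lists $F_i$ of unitaries of $N_i$, and let $r\in\mathbb N$. For most $i$, every subtracial vector $\xi$ over $N_i$ with $D(\xi)\leq\delta$ satisfies $\|[w,\xi]\|\leq\varepsilon$ for all products $w$ of at most $r$ members of $F_i$.
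\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\Psi:=\frac12(\Phi_\xi+\Phi_\xi^*)$, $b:=(1-\Psi(1))^{1/2}$, and $\Phi(a):=\Psi(a)+bab$. Then $\Phi$ is unital and trace-preserving, and for every unitary $u$,
\[
\|\Phi(u)-u\|_2^2\leq2-2\ip{\Phi(u)}{u}=\|[u,\xi]\|^2+\|[u,b]\|_2^2\leq2\|\Phi(u)-u\|_2.
\]
The Powers--St\o rmer inequality gives $\|[u,b]\|_2^2\leq\|[u,\Psi(1)]\|_1\leq2\|[u,\xi]\|$. So $\Phi$ almost fixes $F$ when $D(\xi)$ is small, and we may apply the definition to $\Phi$.

(2) Otherwise, choose counterexamples $\xi_i$ for most $i$. Let $\xi$ be a vector over $P$ whose coefficient is the restriction of $E_P\circ(\Phi_{\xi_i})_\cU$. For every unitary $u=(u_i)_\cU$ of $P$ we have $\|[u,\xi]\|^2=2\tau(\Phi_\xi(1))-2\operatorname{Re}\ip{\Phi_\xi(u)}{u}=\lim_\cU\|[u_i,\xi_i]\|^2$. As there are finitely many words of length at most $r$, this contradicts (1).
\end{proof}

\section{An obstruction inside a single algebra}

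In this section, $(M,\tau)$ is a tracial von Neumann algebra and $F$ is a list of contractions in $M$. No constant depends on $M$ or $F$.

\subsection{The size of a subtracial map}

We first need a quantitative form of compactness.

\begin{defn}
A \textbf{gauge} is a nonnegative function on $M$ of the form $Q(a)=\ip{a\chi a^*}{\kappa}$, where $\chi$ and $\kappa$ are vectors in a weakly coarse bimodule and $\chi$ is subtracial. Let $|Q|$ be the infimum of $\|\kappa\|$ over such presentations. The \textbf{size} of a subtracial map $\Phi$ is the infimum, possibly $\infty$, of $|Q|$ over the gauges satisfying
\begin{equation}\label{eq:size}
\|\Phi(a)\|_2\leq\tfrac1{16}\|a\|_2+Q(a)^{1/2}\qquad(a\in M).
\end{equation}
We write $\sz(\xi)$ for $\sz(\Phi_\xi)$.
\end{defn}

For example, if $\Phi$ is compact and has $d$ singular values above $\frac1{16}$, then $\sz(\Phi)\leq\sqrt d$. To see this, let $\chi$ be the projection onto $\C1$ and let $\kappa$ be the corresponding spectral projection of $|\Phi|$.

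\begin{lem}\label{lem:size}
Let $\xi$ be a subtracial vector and let $\Phi,\Psi$ be subtracial maps.
\begin{enumerate}
\item $\sz(T_\nu\xi)\leq\lambda(\nu)\sz(\xi)$. In particular, $\sz(w\xi w^*)\leq\sz(\xi)$ for every contraction $w$.
\item If $\|\Psi-\Phi\|\leq\frac78$ on $L^2(M)$, then $\sz(\Psi^{64})\leq64^2\sz(\Phi)$.
\item If $p$ is a projection and $\ip{\Phi(p)}{p}\geq\frac9{16}\tau(p)$, then $\sz(\Phi)\geq\frac14\|p\|_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Q(a)=\ip{a\chi a^*}{\kappa}$ satisfy \eqref{eq:size} for $\Phi_\xi$. By \eqref{eq:coef} and Cauchy--Schwarz, \eqref{eq:size} holds for $\Phi_{T_\nu\xi}$ with the gauge
\[
\iint Q(v^*aw)\,d\nu(w)\,d\nu(v)=\ip{a(T_\nu\chi)a^*}{T_\nu\kappa},
\]
and $\|T_\nu\kappa\|\leq\lambda(\nu)\|\kappa\|$.

(2) For any gauge $Q$ and subtracial vector $\zeta$, the function $Q\circ\Phi_\zeta$ is a gauge with $|Q\circ\Phi_\zeta|\leq|Q|$. It is presented by $\zeta\otimes_M\chi\otimes_M\bar\zeta$ and $\zeta\otimes_M\kappa\otimes_M\bar\zeta$. Also, weighted direct sums show that $|\avg_jQ_j|\leq\max_j|Q_j|$. Now let $Q$ satisfy \eqref{eq:size} for $\Phi$. Then $\|\Psi(a)\|_2\leq\frac{15}{16}\|a\|_2+Q(a)^{1/2}$. Since $(\frac{15}{16})^{64}<\frac1{16}$, iterating gives
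\[
\|\Psi^{64}(a)\|_2\leq\tfrac1{16}\|a\|_2+\Big(64^2\avg_{0\leq j<64}Q(\Psi^j(a))\Big)^{1/2}.
\]

(3) Taking $a=p$ in \eqref{eq:size} gives $\frac14\tau(p)\leq Q(p)\leq\|p\|_2|Q|$.
\end{proof}

\subsection{Pieces}

\begin{defn}
A \textbf{piece} is a pair $(p,\xi)$, where $p\in M$ is a nonzero projection and $\xi=p\xi p$ is a symmetric subtracial vector. Its \textbf{error} is
\[
\err(p,\xi):=\ip{(1-\Phi_\xi)p}{p}+D(p)^2+2\avg_{y\in F}\ip{(1-\Phi_\xi)(pyp)}{pyp}.
\]
\end{defn}

The three terms are nonnegative, and the first equals $\tau(p)-\|\xi\|^2=\tau(p-h_\xi)$. The other two add up to the average of $\tau((y^*y+yy^*)p)-2\ip{\Phi_\xi(y)}{y}$. Replacing $p$ by $h_\xi$ in this expression gives $\|[y,\xi]\|^2$. Consequently,
\begin{equation}\label{eq:err}
D(\xi)^2\leq\err(p,\xi)\leq D(\xi)^2+3\tau(p-h_\xi).
\end{equation}

The next lemma turns an almost central vector into a piece of arbitrarily small error, at a fixed cost in size. Its proof imitates the passage from a graph of large average degree to a subgraph of large minimum degree.

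\begin{lem}\label{lem:piece}
For every $\eta>0$ there is $\beta_0>0$ with the following property. Let $\omega$ be a nonzero symmetric subtracial vector, and put $h:=h_\omega$ and $\mu:=\tau(h)$. If $\tau(h-h^2)\leq\mu/30$ and $D(\omega)^2\leq\beta_0\mu$, then there is a piece $(q,\xi)$ with
\[
q\leq8h,\quad\tau(q)\geq\mu/2,\quad\err(q,\xi)\leq\eta\tau(q),\quad\sz(\xi)\leq64^2\sz(\omega).
\]
\end{lem}

\begin{proof}
Put $q_0:=1$ and, recursively,
\[
g_k:=h_{q_k\omega q_k}=q_k\Phi_\omega(q_k)q_k,\qquad q_{k+1}:=1_{[t_k,\infty)}(g_k),
\]
where $t_k\in[\frac18,\frac14]$ is given by Lemma \ref{lem:D}(3). The projections $q_k$ decrease, $g_0=h$, and $q_1\leq8h$. Since $\|g_k\|_2^2\leq\mu$, Lemma \ref{lem:D} gives
\[
D(g_k)\leq2D(\omega)+4D(q_k),\qquad D(q_{k+1})^2\leq128\sqrt\mu\,D(g_k).
\]
So for each fixed $k$, the ratios $D(q_k)/\sqrt\mu$ and $D(g_k)/\sqrt\mu$ are bounded by functions of $\beta_0$ that tend to $0$ with $\beta_0$.

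Put $e_k:=q_k-q_{k+1}$. Expanding $\tau(g_{k+1})=\ip{\Phi_\omega(q_k-e_k)}{q_k-e_k}$, we find
\[
\tau(g_{k+1})\geq\tau(g_k)-2\tau(g_ke_k)\geq\tau(g_k)-\tfrac12\tau(e_k).
\]
Thus $\tau(g_k)-\frac12\tau(q_k)$ is nondecreasing. Moreover, $\tau(he_0)\leq\frac43\tau(h-h^2)$ and $\tau(q_1)\leq\mu+8\tau(h-h^2)\leq2\mu$, whence
\[
\tau(g_1)-\tfrac12\tau(q_1)\geq\tfrac12\mu-\tfrac{20}3\tau(h-h^2)\geq\tfrac14\mu.
\]
As $g_k\leq q_k$, we conclude that $\mu/2\leq\tau(q_k)\leq2\mu$ for all $k\geq1$.

Fix an integer $K\geq1664/\eta$. There is $1\leq k\leq K$ with $\tau(e_k)\leq2\mu/K$; put $q:=q_k$ and $g:=g_k$. Fix a Lipschitz function $f\geq0$ on $[0,1]$, depending only on $K$, such that
\[
f(0)=0,\qquad f(t)^2\leq\min(1-t,\tfrac78),\qquad f(t)^2\geq1-t-\tfrac1K\ \text{ for }t\geq\tfrac18.
\]
View $b:=f(g)$ as a vector in $L^2(M)$, with coefficient $a\mapsto bab$, and let $\xi':=q\omega q\oplus b$. Then $h_{\xi'}=g+b^2\leq q$, so $(q,\xi')$ is a piece. We have
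\[
\tau(q-h_{\xi'})\leq\tau(q)/K+\tau(e_k)\leq4\mu/K
\]
and $D(\xi')\leq D(\omega)+2D(q)+\operatorname{Lip}(f)D(g)$. By \eqref{eq:err}, $\err(q,\xi')\leq13\mu/K$ once $\beta_0$ is small enough in terms of $K$.

Finally, let $\xi$ have coefficient $\Phi_{\xi'}^{64}$. Since $1-t^{64}\leq64(1-t)$ on $[-1,1]$, the piece $(q,\xi)$ has error at most $832\mu/K\leq\eta\tau(q)$. The bound on its size follows from Lemma \ref{lem:size}(1) and (2), because $\|\Phi_{\xi'}-\Phi_{q\omega q}\|\leq\|b\|^2\leq\frac78$.
\end{proof}

\subsection{Orthogonalizing almost central projections}

The following is a substitute for removing from each set in a sequence the union of its predecessors. What matters is that the estimates do not depend on the length of the sequence.

\begin{lem}\label{lem:orth}
Let $p_1,\ldots,p_n\in M$ be projections, $S:=\sum_jp_j$, and $\gamma>0$. There are elements $v_j=v_jp_j$ of $M$ such that
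\begin{enumerate}
\item $\sum_jv_jv_j^*=S(\gamma+S)^{-1}$;
\item $\sum_{k<j}\|p_kv_j\|_2^2\leq\gamma\tau(S)$;
\item $\sum_jD(v_j)^2\leq9\gamma^{-1}\sum_jD(p_j)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For a matrix over $M$, let $\|\cdot\|_2^2$ be the sum of the squared $2$-norms of its entries. Let $V$ be the row $(p_1,\ldots,p_n)$ and let $E:=\operatorname{diag}(p_1,\ldots,p_n)$. Block Gaussian elimination gives a Cholesky factorization
\[
\gamma+V^*V=B^*B
\]
in $M_n(M)$, where $B$ and $B^{-1}$ are upper triangular and the diagonal entries $B_{jj}$ are positive and invertible. We have $\|B^{-1}\|\leq\gamma^{-1/2}$, and $B$ commutes with $E$ because $V^*V$ does. Put $v=(v_1,\ldots,v_n):=VB^{-1}$, so that $v=vE$.

Item (1) is the identity $vv^*=V(\gamma+V^*V)^{-1}V^*$. Since $V^*v=B^*-\gamma B^{-1}$, we have $p_kv_j=-\gamma(B^{-1}E)_{kj}$ for $k<j$. So the sum in (2) is at most $\gamma^2\|B^{-1}E\|_2^2\leq\gamma\tau(S)$.

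For (3), put $A:=\binom{V}{\sqrt\gamma\,1_n}$. Then $W:=AB^{-1}$ is an isometry with first row $v$. Fix $y\in F$, acting on matrices entrywise, and put
\[
c:=\gamma^{-1/2}\|[y,V]\|_2,\qquad Y:=ByB^{-1},\qquad Z:=By^*B^{-1}.
\]
Then $\|yW-WY\|_2=\|[y,A]B^{-1}\|_2\leq c$, and likewise $\|y^*W-WZ\|_2\leq c$. Hence both $Y$ and $Z^*$ are within $c$ of $W^*yW$, and $\|Y-Z^*\|_2\leq2c$.

The matrix $Y$ is upper triangular with diagonal entries $B_{jj}yB_{jj}^{-1}$, while $Z^*$ is lower triangular with diagonal entries $B_{jj}^{-1}yB_{jj}$. The map $a\mapsto B_{jj}aB_{jj}^{-1}$ is a positive invertible operator on $L^2(M)$, and $|t-1|\leq|t-t^{-1}|$ for $t>0$. Comparing entries, we get $\|Y-y1_n\|_2\leq\|Y-Z^*\|_2\leq2c$. Therefore $\|[y,v]\|_2\leq\|[y,W]\|_2\leq3c$. Squaring and averaging over $y$ gives (3).
\end{proof}

\subsection{The exhaustion}

We can now show that compactness, nonamenability, and a finite amount of rigidity are incompatible.

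\begin{prop}\label{prop:core}
For every $\delta>0$ there are $\eta,\beta>0$ such that no $(M,\tau)$, $F$, and $\nu$ satisfy all of the following:
\begin{enumerate}
\item[(a)] There is a piece $(1,\xi)$ of finite size with $\err(1,\xi)\leq\eta$.
\item[(b)] $\lambda(\nu)\leq10^{-5}$.
\item[(c)] Every subtracial vector $\zeta$ with $D(\zeta)\leq\delta$ satisfies $\|T_\nu\zeta-\zeta\|\leq10^{-12}$ and $D(T_\nu\zeta)\leq\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\alpha:=10^{-4}$. Choose $\eta\leq\alpha$ with $(1+6/\alpha)\sqrt{2\eta}\leq\delta$. Let $\beta_0$ be given by Lemma \ref{lem:piece} for this $\eta$, and let $\beta^2:=\alpha\beta_0/20$. Suppose that (a), (b), and (c) hold.

\emph{Step 1: choosing the pieces.} We choose pieces $(p_j,\xi_j)$ one at a time, writing $S_j:=p_1+\cdots+p_j$ and $S_0:=0$. Call a piece $(p,\xi)$ \textbf{available at stage $j$} if
\[
\err(p,\xi)\leq\eta\tau(p)\quad\text{and}\quad\tau(S_{j-1}p)\leq\alpha\tau(p),
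\]
and call $\sz(\xi)/\tau(p)$ its \textbf{cost}. By Lemma \ref{lem:size}(3), an available piece costs at least $1/(4\|p\|_2)\geq\frac14$. As long as $\tau(S_{j-1})\leq\alpha$, the piece in (a) is available. We then let $(p_j,\xi_j)$ be an available piece whose cost is at most twice the infimum of the available costs.

The chosen costs are at most twice that of the piece in (a), so the traces $\tau(p_j)$ are bounded away from $0$. Hence the process stops at some finite $n$. With $S:=S_n$ and $m:=\tau(S)$, we have
\begin{equation}\label{eq:S}
\alpha<m\leq1+\alpha,\qquad\tau(S^2)=m+2\sum_j\tau(S_{j-1}p_j)\leq(1+2\alpha)m.
\end{equation}

\emph{Step 2: assembling them.} Take $v_j$ from Lemma \ref{lem:orth} with $\gamma=\alpha^2$. Put $\zeta_j:=v_j\xi_jv_j^*$ and $\zeta:=\bigoplus_j\zeta_j$. Since $h_{\zeta_j}\leq v_jv_j^*$, the vector $\zeta$ is subtracial. By Lemma \ref{lem:D}(1), Lemma \ref{lem:orth}(3), and \eqref{eq:err},
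\[
D(\zeta)\leq(1+6/\alpha)\sqrt{\eta m}\leq\delta.
\]
Cauchy--Schwarz and \eqref{eq:S} give
\[
\sum_j\tau(v_j^*v_j)=\tau(S(\gamma+S)^{-1})\geq\frac{m^2}{\gamma m+\tau(S^2)}\geq(1-3\alpha)m.
\]
Put $d_j:=p_j-v_j^*v_j\geq0$. Then $\sum_j\tau(d_j)\leq3\alpha m$ and
\[
\|\zeta_j\|^2=\ip{\Phi_{\xi_j}(p_j-d_j)}{p_j-d_j}\geq(1-\eta)\tau(p_j)-2\tau(d_j).
\]
The support of $h_{\zeta_j}$ has trace at most $\tau(p_j)$, so $\tau(h_{\zeta_j}^2)\geq2\|\zeta_j\|^2-\tau(p_j)$. Summing these inequalities, and using Lemma \ref{lem:orth}(2), we obtain
\begin{equation}\label{eq:zeta}
\sum_j\big(\tau(p_j)-\tau(h_{\zeta_j}^2)\big)\leq14\alpha m,\qquad\sum_j\tau(S_{j-1}h_{\zeta_j})\leq\alpha^2m.
\end{equation}

\emph{Step 3: averaging.} Put $\omega_j:=T_\nu\zeta_j$, $\omega:=\bigoplus_j\omega_j$, and $h_j:=h_{\omega_j}$. By (c), $\|\omega-\zeta\|\leq\alpha^3$ and $\sum_jD(\omega_j)^2\leq\beta^2$. In particular $\sum_j\|h_j-h_{\zeta_j}\|_1\leq2\alpha^3$, so \eqref{eq:zeta} gives
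\begin{equation}\label{eq:one}
\sum_j\big(\tau(p_j)-\tau(h_j^2)\big)\leq14\alpha m+4\alpha^3\leq15\alpha m.
\end{equation}
The summands are nonnegative, since $\tau(h_j^2)\leq\|\omega_j\|^2\leq\tau(p_j)$.

Next, the functional $a\mapsto\ip{a(\omega-\zeta)}{\omega-\zeta}$ has a density $g$ with $0\leq g\leq4$ and $\tau(g)\leq\alpha^6$. So $\|g\|_2\leq2\alpha^3$, while $\|S\|_2\leq2$ by \eqref{eq:S}. Using $\tau(S_{j-1}h_j)=\|S_{j-1}^{1/2}\omega_j\|^2$ and $S_{j-1}\leq S$, we get
\begin{equation}\label{eq:two}
\sum_j\tau(S_{j-1}h_j)\leq2\sum_j\tau(S_{j-1}h_{\zeta_j})+2\tau(Sg)\leq2\alpha^2m+8\alpha^3\leq10\alpha^2m.
\end{equation}

\emph{Step 4: a cheaper piece.} Give the index $j$ probability $\tau(p_j)/m$, and consider the conditions
\[
\tau(p_j)-\tau(h_j^2)\leq\frac{\tau(p_j)}{60},\quad\tau(S_{j-1}h_j)\leq\frac{\alpha\tau(p_j)}{32},\quad D(\omega_j)^2\leq\frac{\beta_0\tau(p_j)}2.
\]
By Markov's inequality, \eqref{eq:one}, \eqref{eq:two}, and the choice of $\beta$, they fail with probabilities at most $900\alpha$, $320\alpha$, and $\frac1{10}$. Fix $j$ satisfying all three. Then $\tau(p_j)/2\leq\tau(h_j)\leq\tau(p_j)$, and Lemma \ref{lem:piece} applies to $\omega_j$. The resulting piece $(q,\xi)$ satisfies $\tau(q)\geq\tau(p_j)/4$ and
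\[
\tau(S_{j-1}q)\leq8\tau(S_{j-1}h_j)\leq\alpha\tau(q),
\]
so it was available at stage $j$. By (b) and Lemma \ref{lem:size}(1), its cost is at most
\[
4\cdot64^2\cdot10^{-5}\cdot\frac{\sz(\xi_j)}{\tau(p_j)}<\frac12\cdot\frac{\sz(\xi_j)}{\tau(p_j)}.
\]
This contradicts the choice of $(p_j,\xi_j)$.
\end{proof}

\section{Property (T) subalgebras of ultraproducts}

Throughout this section, $N_i\in\cH$, $\cN:=\prod_\cU N_i$, and $P\subseteq\cN$ has property (T).

\subsection{Almost invariant densities}

A \textbf{density} is a positive operator $\rho$ on $L^2(N_i)$ with $\Tr(\rho)=1$. It defines the normal state $\varphi_\rho(a):=\Tr(\rho a)$ on $N_i$.

\begin{prop}\label{prop:density}
Fix finitely many unitaries of $P$, unitary lifts of them, and $0<\theta<1$. For most $i$ there is a density $\rho$ such that $\|\varphi_\rho-\tau\|<2\theta$ and $\|[u,\rho]\|_1\leq\theta$ for each of the given lifts $u\in N_i$.
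\end{prop}

\begin{proof}
We first choose constants. Take $\ell\in\mathbb N$ with $(1-\theta/4)^{\ell/2}\leq10^{-5}$. Apply Lemma \ref{lem:T} with $\varepsilon:=10^{-12}\sqrt\theta/(2\ell)$. This yields a list $F$ containing the given unitaries and a constant that we write as $2\delta$. Let $\eta,\beta$ be given by Proposition \ref{prop:core} for this $\delta$. Finally, choose $k$ and then $r$ so large that
\begin{gather*}
s:=\big(32\theta^{-2}\sqrt{2/k}\big)^{1/2}\leq\tfrac12\min\big(\delta,\beta\sqrt\theta/4\big),\\
\sqrt{2/r}\leq\beta\sqrt\theta/4,\qquad4\sqrt{2|F|/r}\leq\theta/(4k).
\end{gather*}
Lift $F$, using the given lifts, and fix any $i$ for which Lemma \ref{lem:T}(2) holds with this $r$. Write $N$ and $F$ for $N_i$ and $F_i$. We assume that there is no density as in the statement and derive a contradiction.

Let $\mathcal K$ be the convex set of states $\varphi_\rho$ such that $\|[u,\rho]\|_1\leq\theta$ for all $u\in F$. It misses the open ball of radius $2\theta$ about $\tau$. By the Hahn--Banach theorem there is $0\leq a\leq1$ in $N$ with $\tau(a)\geq\theta$ and
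\begin{equation}\label{eq:HB}
\varphi(a)\leq\tau(a)-\theta\qquad(\varphi\in\mathcal K).
\end{equation}
(If $\mathcal K$ is empty, take $a=1$.) On any $N$-bimodule, put $T\xi:=\frac12(\xi+\avg_{u\in F}u\xi u^*)$. Then $0\leq T\leq1$ and $D(\xi)^2=4\ip{(1-T)\xi}{\xi}$, so the spectral theorem gives
\begin{equation}\label{eq:smooth}
D(T^j\xi)\leq\sqrt{2/j}\,\|\xi\|\qquad(j\geq1).
\end{equation}
By Lemma \ref{lem:D}(3), there is $t\in[\tau(a)-\frac\theta2,\tau(a)-\frac\theta4]$ such that the projection $e:=1_{[t,\infty)}(T^ka)$ satisfies $D(e)\leq s$. Since $\tau(a)=\tau(T^ka)\leq t+\tau(e)$, we have $\tau(e)\geq\theta/4$.

Let $M:=eNe$, with its normalized trace and the list $eFe$, and denote the associated seminorm by $D_M$. The operation $T'\xi:=eT^r(e\xi e)e$ is an average of maps $\xi\mapsto w\xi w^*$ with $w$ a contraction in $M$. Hence $(T')^\ell=T_\nu$ for a finitely supported probability measure $\nu$ on the unit ball of $M$. We verify the three conditions of Proposition \ref{prop:core} for $M$, $eFe$, and $\nu$.

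(a) Let $B\subseteq N$ be an amenable subalgebra relative to which $N$ has the Haagerup property, and let $\Phi$ belong to a net as in Definition \ref{def:H}. Replacing $\Phi$ by $\frac12(\Phi+\Phi^*)$, we may assume that it is self-adjoint. Far enough along the net, the map $x\mapsto e\Phi(x)e$ on $M$ is the coefficient of a piece $(1_M,\xi)$ of error at most $\eta$. The projection $f:=1_{(1/16,1]}(|\Phi|)\in\langle N,e_B\rangle$ has finite trace, and for $x\in N$,
\[
\|\Phi(x)\|_2\leq\tfrac1{16}\|x\|_2+\|f(x)\|_2,\qquad\|f(x)\|_2^2=\ip{xe_Bx^*}{f}.
\]
The inner product is taken in $L^2\langle N,e_B\rangle$, which is weakly coarse because $B$ is amenable \cite{Connes}. The vectors $\chi:=\tau(e)^{-1/2}ee_Be$ and $\kappa:=\tau(e)^{-1/2}efe$ therefore define a gauge on $M$ showing that $\sz(\xi)<\infty$.

(b) Let $K$ be a unit vector in the coarse $N$-bimodule and put $K':=T^rK$. We claim that $\|eK'e\|^2\leq1-\theta/4$. We may assume that $\|K'\|\geq\frac12$. By \eqref{eq:smooth}, the density $\rho:=K'K'^*/\|K'\|^2$ satisfies
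\[
\|[u,\rho]\|_1\leq4\|[u,K']\|\leq4\sqrt{2|F|/r}\leq\theta/(4k)\qquad(u\in F).
\]
Thus $\varphi_\rho\in\mathcal K$, and \eqref{eq:HB} gives $\varphi_\rho(T^ka)\leq\varphi_\rho(a)+\theta/4\leq t-\theta/4$. Since $T^ka\geq te\geq t-(1-e)$, it follows that $\varphi_\rho(e)\leq1-\theta/4$, which proves the claim. The coarse $M$-bimodule is contained in that of $N$, so $\lambda(\nu)\leq(1-\theta/4)^{\ell/2}\leq10^{-5}$.

(c) Let $\zeta$ be subtracial over $M$ with $D_M(\zeta)\leq\delta$. Every $M$-bimodule has the form $eHe$ for an $N$-bimodule $H$, and $\zeta':=\tau(e)^{1/2}\zeta$ is subtracial over $N$. We have $D(\zeta')\leq D_M(\zeta')+2D(e)\leq2\delta$. By the choice of $i$, $\|T^r\zeta'-\zeta'\|\leq\varepsilon$, and so $\|T'\zeta'-\zeta'\|\leq\varepsilon$. Since $T'$ is a contraction,
\[
\|T_\nu\zeta-\zeta\|\leq\ell\varepsilon\,\tau(e)^{-1/2}\leq10^{-12}.
\]
Finally, $T_\nu\zeta'=e(T^r\zeta'')e$ for some subtracial $\zeta''$. Lemma \ref{lem:D}(1) and \eqref{eq:smooth} now give
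\[
D_M(T_\nu\zeta)\leq D(T_\nu\zeta)\leq\tau(e)^{-1/2}\big(\sqrt{2/r}+2s\big)\leq\beta.
\]
All three conditions hold, contradicting Proposition \ref{prop:core}.
\end{proof}

\subsection{Applying the arguments of Connes and Haagerup}

The remaining step uses neither the rigidity of $P$ nor the assumption that $N_i\in\cH$, except through Proposition \ref{prop:density}.

\begin{proof}[Proof of Theorem \ref{main:1}]
Let $G$ be a countable list of unitaries generating $P$, closed under adjoints, and fix unitary lifts compatible with adjoints. We drop the index $i$ from lifts, and all limits are along $\cU$. By Proposition \ref{prop:density} and a diagonal argument, there are densities $\rho$ with $\|\varphi_\rho-\tau\|\to0$ and $\|[u,\rho]\|_1\to0$ for all $u\in G$. After a small perturbation, each $\rho$ has finite rank, rational eigenvalues, and range contained in $N_i$.

Write $\rho=\int_0^\infty1_{(s,\infty)}(\rho)\,ds=\sum_tc_tf_t$, a finite sum in which the $f_t$ are finite-rank projections and the $c_t$ are positive rationals. Connes' joint distribution argument \cite{Connes} and the Powers--St\o rmer inequality give
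\[
\sum_tc_t\|[u,f_t]\|_{\mathrm{HS}}^2\leq2\|[u,\rho^{1/2}]\|_{\mathrm{HS}}\leq2\|[u,\rho]\|_1^{1/2}\longrightarrow0.
\]
Let $(b^t_k)_k\subseteq N_i$ be an orthonormal basis of the range of $f_t$. Since $\sum_tc_t\Tr(f_t)=1$, some matrix subfactor $A_i\subseteq N_i$ contains systems of matrix units $(e^t_{kl})_{k,l\leq\Tr(f_t)}$, with $\tau(e^t_{11})=c_t$, whose supports are orthogonal and sum to $1$. Put
\[
u':=\sum_{t,k,l}\ip{ub^t_l}{b^t_k}e^t_{kl}\in A_i,\qquad\zeta:=\sum_{t,k}b^t_k\otimes e^t_{1k}\in L^2(N_i)\otimes L^2(N_i).
\]
Then $u'$ is a contraction and $(u^*)'=(u')^*$. Direct computation gives $\ip{x\zeta}{\zeta}=\varphi_\rho(x)$ and $\ip{\zeta x}{\zeta}=\tau(x)$ for $x\in N_i$, as well as
\[
\|u\zeta-\zeta u'\|^2=\sum_tc_t\|(1-f_t)uf_t\|_{\mathrm{HS}}^2\longrightarrow0.
\]

By Dixmier's averaging theorem, there are unitaries $w_1,\ldots,w_J\in N_i$ for which both $\avg_jw_jxw_j^*$ and $\avg_jw_j^*xw_j$ are as close in norm to $\tau(x)$ as we like, for all $x$ in any given finite set. Put $a_j:=J^{-1/2}\sum_{t,k}b^t_kw_je^t_{1k}$. For a suitable choice of the $w_j$, the three formulas for $\zeta$ become
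\begin{gather*}
\Big\|\sum_ja_ja_j^*-1\Big\|_1\to0,\qquad\Big\|\sum_ja_j^*a_j-1\Big\|_1\to0,\\
\sum_j\|ua_j-a_ju'\|_2^2\to0\qquad(u\in G),
\end{gather*}
with $\sum_ja_j^*a_j\leq2$. Multiplying every $a_j$ on the left by $1_{[0,2]}(\sum_ja_ja_j^*)$ does not affect these limits, so we may assume that $\sum_ja_ja_j^*\leq2$ as well.

Let $\mathcal C$ be the commutant of $\{u\oplus u':u\in G\}$ in $M_2(\cN)$. It contains $1\oplus0$ and $0\oplus1$, so its central projections have the form $z\oplus z'$. We claim that $\tau(z)=\tau(z')$ for each of them. Suppose not, and lift $z$ and $z'$ to projections. Let $g:=\sum_j\pm a_j$, with independent uniform signs. Then
\[
\lim\mathbb E\|zg-gz'\|_2^2=\lim\sum_j\|za_j-a_jz'\|_2^2\geq\big(\tau(z)^{1/2}-\tau(z')^{1/2}\big)^2>0,
\]
whereas $\mathbb E\|ug-gu'\|_2^2\to0$ for all $u\in G$. Expanding into the three pairings shows that $\mathbb E\|zg-gz'\|_2^4\leq\mathbb E\|g\|_4^4\leq12$.

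Apply the Paley--Zygmund inequality to $\|zg-gz'\|_2^2$. Apply Markov's inequality to $\|g\|_4^4$ and to a sum of the terms $\|ug-gu'\|_2^2$ with summable positive weights. This lets us choose the signs so that $\|g\|_4$ stays bounded, $\|zg-gz'\|_2$ stays bounded away from $0$, and $\|ug-gu'\|_2\to0$ for all $u\in G$. Being bounded in $L^4$, this family defines an element $g\in L^2(\cN)$. The matrix $\left(\begin{smallmatrix}0&g\\0&0\end{smallmatrix}\right)$ then lies in $L^2(\mathcal C)$ but does not commute with $z\oplus z'$, which is absurd.

By the claim, $1\oplus0$ and $0\oplus1$ have the same center-valued trace in $\mathcal C$, so they are equivalent there. In other words, some unitary $w=(w_i)_\cU\in\cN$ satisfies $u=wu'w^*$ for all $u\in G$. Hence $P\subseteq\prod_\cU w_iA_iw_i^*$.
\end{proof}

\section{Consequences for first-order theories}

We will use the following standard facts.

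\begin{fact}\label{fact:irr}
Let $A_i\subseteq M_i$ be matrix subfactors of finite factors.
\begin{enumerate}
\item The commutant of $\prod_\cU(A_i'\cap M_i)$ in $\prod_\cU M_i$ is $\prod_\cU A_i$.
\item If $\pi_i:\SL_3(\Z)\to U(A_i)$ are irreducible representations, then $(\pi_i)_\cU$ generates a property (T) algebra whose commutant in $\prod_\cU M_i$ is $\prod_\cU(A_i'\cap M_i)$.
\end{enumerate}
\end{fact}

Item (1) follows by averaging over $U(A_i'\cap M_i)$. Item (2) is Kazhdan's inequality for the conjugation representations on $L^2(M_i)$.

\subsection{$\forall\exists$-theories}

For each prime $p$, the doubly transitive action of $\SL_3(\Z)$ on the projective plane modulo $p$ gives an irreducible representation of dimension $p^2+p$. By the prime number theorem, $M_n(\C)$ has a corner of such a dimension whose trace tends to $1$ with $n$. So Fact \ref{fact:irr}(2) shows that every matrix ultraproduct has an irreducible property (T) subfactor, as asserted in Theorem \ref{main:2}.

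\begin{proof}[Proof of Theorem \ref{main:2}]
Let $P\subseteq M$ be an irreducible property (T) subfactor. Contractions in $M$ are subtracial vectors over $P$. By Lemma \ref{lem:T}(1), there are a list $F$ of unitaries of $P$ and $\delta>0$ such that every contraction $a\in M$ with $D(a)<\delta$ satisfies $\|a-\tau(a)\|_2\leq\frac12$. This says that a certain nonnegative universal formula vanishes at $F$.

Suppose that there is no sentence $\sigma$ as in the theorem. Let $\psi(\vec x)$ be any nonnegative universal formula with a zero in $M$, and let $\varepsilon>0$. The $\forall\exists$-sentence $\sup_{\vec x}\max(\varepsilon-\psi(\vec x),0)$ is positive in $M$, and hence in some member of $\cH$. By compactness, $M$ embeds into an ultraproduct $\cN$ of members of $\cH$ in a way that preserves the zeros of all such $\psi$. In particular, no trace-zero unitary of $\cN$ commutes with $F$. But Theorem \ref{main:1} shows that $P'\cap\cN$ contains a II$_1$ factor $\prod_\cU(A_i'\cap N_i)$, a contradiction.
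\end{proof}

\subsection{The hyperfinite II$_1$ factor}

\begin{proof}[Proof of Theorem \ref{main:3}]
By the Murray--von Neumann uniqueness theorem, it suffices to show that each finite set $X\subseteq N$, viewed diagonally in some ultrapower $N^\cU$, lies in an ultraproduct of matrix subfactors of $N$. In case (1) we have $N\subseteq P\subseteq N^\cU$ with $P$ of property (T), and Theorem \ref{main:1} applies at once.

In case (2), identify $N^\cU$ with $\cR^\cU$. A finite subset of $\cR$ is approximately contained in a unital copy of $M_n(\C)$ for every sufficiently large $n$. So $X\subseteq\prod_\cU B_i$ for matrix subfactors $B_i\subseteq\cR$ that are generated by irreducible representations of $\SL_3(\Z)$. By Fact \ref{fact:irr}(2), there is a property (T) subalgebra $P\subseteq N^\cU$ such that $X$ commutes with $P'\cap N^\cU$. Theorem \ref{main:1} gives matrix subfactors $A_i\subseteq N$ with $P\subseteq\prod_\cU A_i$. Then $X$ commutes with $\prod_\cU(A_i'\cap N)$, and Fact \ref{fact:irr}(1) yields $X\subseteq\prod_\cU A_i$.
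\end{proof}

\subsection{The embedding problem for Haagerup algebras}

\begin{fact}\label{fact:CEP}
There is a separable II$_1$ factor that embeds into no ultraproduct of matrix algebras \cite{MIP}. Every separable II$_1$ factor embeds into a II$_1$ factor with property (T) \cite[Theorem A]{CDI}.
\end{fact}

\begin{proof}[Proof of Theorem \ref{main:4}]
By Fact \ref{fact:CEP}, some property (T) factor $P$ embeds into no ultraproduct of matrix algebras. Suppose that $P\subseteq\prod_\cU N_i$, where each $N_i$ has the Haagerup property. Free products preserve the Haagerup property \cite{Boca,Jol}, so after replacing $N_i$ by $N_i*L(\F_2)$ we may assume that each $N_i$ is a II$_1$ factor. This contradicts Theorem \ref{main:1}.
\end{proof}

The conclusion of Conjecture \ref{conj} fails whenever $N$ itself has a diffuse property (T) subfactor. We do not know whether rigidity inside $N$ is the only obstruction.

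\begin{question}
Let $N_i$ be arbitrary II$_1$ factors and let $P\subseteq\prod_\cU N_i$ have property (T). Are there property (T) subalgebras $P_i\subseteq N_i$ such that $P\subseteq\prod_\cU P_i$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AP} C. Anantharaman and S. Popa, \emph{An introduction to II$_1$ factors}, book draft.

\bibitem{Boca} F. Boca, \emph{On the method of constructing irreducible finite index subfactors of Popa}, Pacific J. Math. \textbf{161} (1993), 201--231.

\bibitem{CDI} I. Chifan, D. Drimbe, and A. Ioana, \emph{Embedding universality for II$_1$ factors with property (T)}, Adv. Math. \textbf{417} (2023), 108934.

\bibitem{Connes} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{CJ} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. \textbf{17} (1985), 57--62.

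\bibitem{FHS} I. Farah, B. Hart, and D. Sherman, \emph{Model theory of operator algebras III: elementary equivalence and II$_1$ factors}, Bull. London Math. Soc. \textbf{46} (2014), 609--628.

\bibitem{GP} I. Goldbring and J. Pi, \emph{On the first-order free group factor alternative}, arXiv:2305.08168; published as \emph{On the first-order free group factor elementary equivalence}, J. Operator Theory \textbf{94} (2025), 129--150.

\bibitem{Haa} U. Haagerup, \emph{A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal. \textbf{62} (1985), 160--201.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem{Jol} P. Jolissaint, \emph{Haagerup approximation property for finite von Neumann algebras}, J. Operator Theory \textbf{48} (2002), 549--571.

\bibitem{Kun} G. Kun, \emph{On sofic approximations of property (T) groups}, arXiv:1606.04471.

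\bibitem{KE23} S. Kunnawalkam Elayavalli, \emph{Remarks on the diagonal embedding and strong 1-boundedness}, Doc. Math. \textbf{28} (2023), 671--681.

\bibitem{KE} S. Kunnawalkam Elayavalli, \emph{50 open problems: ultraproduct II$_1$ factors}, arXiv:2511.20377.

\bibitem{OpenAI} OpenAI, \emph{An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.

\bibitem{Pet} J. Peterson, \emph{On ultraproduct approximations and property (T) factors}, arXiv:2605.16669.

\bibitem{Popa} S. Popa, \emph{On a class of type II$_1$ factors with Betti numbers invariants}, Ann. of Math. \textbf{163} (2006), 809--899.

\end{thebibliography}

\end{document}
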